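\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[a4paper,vmargin={3.5cm,3.5cm},hmargin={2.5cm,2.5cm}]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\def\T{{\mathbb T}}
\def\R{{\mathbb R}}
\def\CC{{\mathbb C}}
\def\A{{\mathcal A}}
\def\F{{\mathcal F}}
\def\E{{\mathbf E}}
\def\PP{{\mathbf P}}
\def\Q{{\mathbf Q}}
\def\ve{\varepsilon}
\def\ind{{\bf 1}}
\DeclareMathOperator{\diam}{diam}

\title{Dimension drop for harmonic measure on Galton--Watson fractals and conformal Cantor repellers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We embed the boundary of a supercritical Galton--Watson tree in the plane by means of finitely many conformal contractions with separated images, and study the point at which Brownian motion hits the resulting Cantor set. We show that its law is a.s.~carried by a subset of strictly smaller Hausdorff dimension. The tree is allowed to be deterministic, and in that case the result proves Volberg's conjecture: on every conformal Cantor repeller, the dimension of harmonic measure is strictly less than the dimension of the repeller. We also establish the dimension drop for Mandelbrot percolation in $\R^d$, $d\geq 2$, whenever the limit set has dimension between $d-2$ and $d$.

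\smallskip
\noindent{\bf AMS 2020 Classification Numbers.} 31A15, 60J80, 37F35, 28A80.
\end{abstract}

\section{Introduction}

Fix $N\geq 2$, and let $A$ be a random non-empty subset of $\{1,\ldots,N\}$. We assume that $p_i=\PP(i\in A)>0$ for every $i$, and that $m=\sum_i p_i>1$. Attach an independent copy $A_v$ of $A$, called a mark, to each finite word $v$ in the alphabet $\{1,\ldots,N\}$. The words $i_1\cdots i_n$ such that $i_k\in A_{i_1\cdots i_{k-1}}$ for all $k\leq n$ form a Galton--Watson tree $\T$ of mean offspring $m$. Its boundary $\partial\T$ is a compact subset of $\Sigma=\{1,\ldots,N\}^{\mathbb N}$. The deterministic choice $A=\{1,\ldots,N\}$ is permitted.

Throughout, $\dim$ denotes Hausdorff dimension, and the dimension of a measure is the least dimension of a Borel set carrying it. When the offspring number is not constant, Lyons, Pemantle and Peres \cite{LPP95,LPP96} proved that the harmonic measure of a transient simple or biased random walk on $\T$ has smaller dimension than $\partial\T$. Lin \cite{Lin} and Rousselin \cite{Rou} computed this dimension, and Lin showed that it exceeds the dimension of the visibility measure. These theorems are the tree versions of an older problem in potential theory, in which $\partial \T$ is a subset of Euclidean space and the random walk is replaced by Brownian motion. That problem is the subject of the present paper.

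Let $D\subset\CC$ be a bounded simply connected domain containing $0$. Let $g_1,\ldots,g_N\colon D\to D$ be univalent holomorphic maps such that the closures of the $g_i(D)$ are pairwise disjoint and contained in $D$. For a word $v=i_1\cdots i_n$ of length $|v|=n$, put
\[
g_v=g_{i_1}\circ\cdots\circ g_{i_n},\qquad r_v=|g_v'(0)|,\qquad p_v=p_{i_1}\cdots p_{i_n}.
\]
Write $x|n$ for the first $n$ letters of $x\in\Sigma$. The map $\pi(x)=\lim_n g_{x|n}(0)$ is a homeomorphism from $\Sigma$ onto a compact set $J$, known as a \emph{Cantor repeller}. We call $K=\pi(\partial\T)\subset J$ a \emph{Galton--Watson fractal}. Its dimension is a.s.~the unique $\delta>0$ for which
\begin{equation}\label{eq:delta}
\lim_{n\to\infty}\frac1n\log\sum_{|v|=n}p_v\,r_v^{\delta}=0 .
\end{equation}
For $z\notin K$, the harmonic measure $\omega^z$ is the distribution of the point at which Brownian motion started from $z$ first hits $K$.

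In the deterministic case $K=J$, the study of $\omega^z$ goes back to Carleson \cite{Ca}. Volberg conjectured that $\dim\omega^z<\dim J$ for every Cantor repeller; see \cite{V92,V93,V22}. If $\dim J>1$, this follows from the general bound $\dim\omega^z\leq 1$ of Jones and Wolff \cite{JW}. The conjecture was proved by Makarov and Volberg \cite{MV} when the $g_i$ are affine, and by Volberg \cite{V92,V93} when $J$ lies on a line. Zdunik \cite{Zd} treated polynomial Julia sets, and Urba\'nski and Zdunik \cite{UZ} covered, in a wider setting, limit sets contained in a real-analytic curve. For other classes of sets we refer to \cite{Ba,BZ,Az,To}. The conjecture cannot follow from the size and homogeneity of $J$ alone: David, Jeznach and Julia \cite{DJJ} constructed Ahlfors regular Cantor sets on which harmonic measure is comparable to Hausdorff measure. As far as we know, the case of a general non-linear repeller has remained open.

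Our main theorem needs no further hypothesis on the maps or on the law of $A$.

\begin{theorem}\label{thm:main}
There is a constant $\ve>0$ such that, almost surely, $K$ contains a Borel set $E$ with
\[
\dim E\leq\delta-\ve=\dim K-\ve\qquad\text{and}\qquad \omega^z(K\setminus E)=0\quad\text{for all } z\notin K .
\]
\end{theorem}

\begin{corollary}[Volberg's conjecture]\label{cor:volberg}
On every Cantor repeller $J$, the dimension of harmonic measure is strictly smaller than $\dim J$.
\end{corollary}

Thus Brownian motion exhibits a dimension drop even on a regular tree, where the random walk does not. Our method also applies to the best known Galton--Watson fractal, whose pieces are not separated. Fix integers $d,b\geq2$ and $p\in(0,1)$. In \emph{Mandelbrot percolation}, the cube $[0,1]^d$ is divided into $b^d$ equal closed subcubes, each is retained independently with probability $p$, and the procedure is repeated in every retained cube.

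\begin{theorem}\label{thm:perc}
Suppose that $\delta=d+\log_b p>d-2$, and let $K$ be the limit set of Mandelbrot percolation, conditioned to be non-empty. Then the conclusion of Theorem~\ref{thm:main} holds for $K$.
\end{theorem}

On a tree, the harmonic measure conditioned to pass through a vertex depends only on the descendants of that vertex. This flow property underlies \cite{LPP95,LPP96,Lin,Rou}, and it fails for Brownian motion. We replace it by the remark that the conditioned measure belongs to a compact convex \emph{set} which depends only on the descendants. After constructing the branching measure in Section~\ref{sec:branch}, we show in Section~\ref{sec:crit} that the dimension drops unless the branching measure itself belongs to this set. The principle that a discrepancy repeated over many scales lowers the dimension is familiar from \cite{Bo,Ba,LPP95}. For a random tree, the exceptional case is excluded in Section~\ref{sec:random} by resampling a subtree.

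The deterministic case, treated in Section~\ref{sec:rep}, is harder. In the absence of a dimension drop there are positive harmonic functions vanishing on $J$ whose Riesz measures have real-analytic ratios. This difficulty was singled out in \cite{V22}. Our new ingredient is a counting argument. Expanding such a ratio in the monomials $z^j\bar z^l$ at a well-chosen periodic point, we produce about $n^2/2$ independent functions of growth $|z|^{n+\delta}$ that vanish on one closed subset of the plane and are harmonic elsewhere. But a bound in the style of Colding--Minicozzi \cite{CM} and Li \cite{Li} allows only $O(n)$ such functions. We were led to this count by the analogous singularity problem for random walks on Fuchsian groups, which was recently solved in \cite{Be,KT}; no result of those papers is used here.

Two natural problems are not addressed below.

\smallskip
\noindent{\bf Question 1.} \textit{Does Corollary~\ref{cor:volberg} extend to Cantor repellers of dimension greater than $d-2$ generated by M\"obius maps of $\R^d$, $d\geq3$?}

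\smallskip
\noindent{\bf Question 2.} \textit{Is the dimension of harmonic measure on Mandelbrot percolation a deterministic and nondecreasing function of $p$?}

\section{The branching measure}\label{sec:branch}

In this section and the next we treat both models together. In the planar model, $d=2$. In the percolation model, we take $D=(0,1)^d$ and $N=b^d$, we let the $g_i$ be the homotheties onto the subcubes, and we set $r_v=b^{-|v|}$. Let $q$ be the extinction probability. Condition on survival and erase all cubes with finite progeny. What remains is a tree $\T$ as in the introduction, where $A$ contains each letter independently with probability $p(1-q)$ and is conditioned to be non-empty. Hence $p_i=p$, equation \eqref{eq:delta} holds, and $K=\pi(\partial\T)$.

Let $[v]\subset\Sigma$ be the set of sequences beginning with $v$, and let $\T_v$ be the tree built from the marks $(A_{vw})_w$. The marks \emph{outside $v$} are the $A_w$ such that $v$ is not a prefix of $w$. They are independent of $\T_v$ and determine whether $v\in\T$. For $x\in\Sigma$, we write $|g_v'(x)|$ for the dilation of $g_v$ at $\pi(x)$. The image under $\pi$ of a measure $\sigma$ on $\Sigma$ is denoted by $\hat\sigma$. The letter $C$ stands for deterministic constants that may change from line to line.

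By the Schwarz--Pick lemma and Koebe's distortion theorem, there are $\theta_0,\theta\in(0,1)$ with
\begin{equation}\label{eq:dist}
\begin{gathered}
C^{-1}r_v\leq|g_v'(x)|\leq Cr_v,\qquad \diam\pi([v])\leq Cr_v,\\
\theta_0^{|v|}\leq r_v\leq C\theta^{|v|},\qquad \diam g_v(D)\leq C\theta^{|v|}.
\end{gathered}
\end{equation}
These bounds are trivial for percolation. In the plane, we also have $|\pi(x)-\pi(y)|\geq C^{-1}r_{x\wedge y}$, where $x\wedge y$ is the longest common prefix. Moreover $J_v=\pi([v])$ satisfies $J_v=g_v(J)=J\cap g_v(D)$.

We need the limiting shapes of small pieces of $J$. For $\psi$ univalent on $D$, put $\langle\psi\rangle=(\psi-\psi(0))/\psi'(0)$. Koebe's theorem and \eqref{eq:dist} give, uniformly in $\psi$ and in the non-empty word $a$,
\begin{equation}\label{eq:koebe}
\langle\psi\circ g_a\rangle'=\langle g_a\rangle'\,\big(1+O(\theta^{|a|})\big)\quad\text{on } D.
\end{equation}
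Let $\xi$ be a left-infinite word, and let $\xi_n$ be the word formed by its last $n$ letters. By \eqref{eq:koebe}, the locally uniform limit
\begin{equation}\label{eq:phi}
\phi_\xi=\lim_{n\to\infty}\langle\psi\circ g_{\xi_n}\rangle
\end{equation}
exists and does not depend on $\psi$. It is univalent, depends continuously on $\xi$, and satisfies $\phi_{\xi v}=\langle\phi_\xi\circ g_v\rangle$. Define $\rho_\xi(x)=|\phi_\xi'(\pi(x))|^\delta$ in the planar model, and $\rho_\xi=1$ for percolation. In both cases,
\begin{equation}\label{eq:weight}
\sup_{x\in\Sigma}\big|\,r_v^{-\delta}|g_v'(x)|^\delta-\rho_\xi(x)\big|\leq C\theta^n\quad\text{if $v$ ends with }\xi_n .
\end{equation}

By the Schauder--Tychonoff theorem, the adjoint of the operator $Lf(x)=\sum_ip_i|g_i'(x)|^\delta f(ix)$ on $C(\Sigma)$ has a probability eigenmeasure $\nu$. Its eigenvalue is $1$ by \eqref{eq:delta} and \eqref{eq:dist}. Thus, for Borel $B\subset\Sigma$,
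\begin{equation}\label{eq:nu}
\nu(vB)=p_v\int_B|g_v'|^\delta\,\mathrm d\nu,\qquad C^{-1}p_vr_v^\delta\leq\nu([v])\leq Cp_vr_v^\delta .
\end{equation}
Set
\[
\mu_n=\sum_{v\in\T,\,|v|=n}p_v^{-1}\,\nu|_{[v]} .
\]
The following construction is classical, see \cite{KP,Fa,MW}. We give a proof in the form that we need.

\begin{lemma}\label{lem:mu}
Almost surely, $\mu_n$ converges weakly to a measure $\mu=\mu_\T$ with $\E\mu=\nu$, and:
\begin{enumerate}
\item[(i)] $\mu(vB)=\int_B|g_v'|^\delta\,\mathrm d\mu_{\T_v}$ for all $v\in\T$ and all Borel $B\subset\Sigma$;
\item[(ii)] the support of $\mu$ is $\partial\T$, and $\pi(x)\in D$ for $\mu$-a.e.~$x$;
\item[(iii)] $\dim K=\delta$, and $\sup_{z,r}r^{-\alpha}\hat\mu(B(z,r))<\infty$ for some $\alpha>d-2$.
\end{enumerate}
\end{lemma}

\begin{proof}
For each word $w$, the sequence $\mu_n([w])$ is a nonnegative martingale of mean $\nu([w])$. It is bounded in $L^2$, because
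\[
\E\big[\mu_n(\Sigma)^2\big]\leq C\iint p_{x\wedge y}^{-1}\,\nu(\mathrm dx)\nu(\mathrm dy)\leq C\sum_v\frac{\nu([v])^2}{p_v}\leq C\sum_v\nu([v])\,r_v^\delta<\infty .
\]
This gives the convergence and $\E\mu=\nu$, while (i) follows from \eqref{eq:nu}. By (i), the probability $t<1$ that $\mu=0$ satisfies $t=\E[t^{|A|}]$. As $|A|\geq1$ and $m>1$, we get $t=0$. Applying this to every $\T_v$ identifies the support. The rest of (ii) follows from $\hat\nu(D)=1$.

The bound $\E\sum_{v\in\T,|v|=n}r_v^\delta\leq C$ gives $\dim K\leq\delta$. In the planar model, for $0<s<\delta$,
\[
\E\iint\frac{\hat\mu(\mathrm dz)\hat\mu(\mathrm dz')}{|z-z'|^{s}}\leq C\,\E\sum_{v}r_v^{-s}\mu([v])^2\leq C\sum_vp_vr_v^{2\delta-s}<\infty .
\]
Hence $\dim K\geq s$, and the bound on balls holds with $\alpha=s/2$. For percolation, $\mu([v])=b^{-\delta|v|}\mu_{\T_v}(\Sigma)$ when $v\in\T$. The variable $\mu(\Sigma)$ is the martingale limit of a branching process with bounded offspring, so it has moments of all orders. By the Borel--Cantelli lemma, $\sup_v b^{\alpha|v|}\mu([v])<\infty$ a.s.~for every $\alpha<\delta$. Both assertions in (iii) follow.
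\end{proof}

In particular $\mu$ has no atoms and $K$ has no isolated points. Since the generation sizes of each $\T_w$ tend to infinity, the branching property also gives the following fact, with probability one.

\smallskip
\noindent{\bf (P)} \textit{Let $w\in\T$, let $a$ be a word, and fix a configuration of the first $n$ generations that has positive probability. Then $w$ has a descendant $v\in\T$ ending with $a$ such that $\T_v$ begins with this configuration.}

\smallskip
Finally we recall some potential theory, for which \cite{PS} is a reference. For a finite measure $\tau$ with compact support, let
\[
V^\tau(z)=\int\log|z-y|\,\tau(\mathrm dy)\quad(d=2),\qquad V^\tau(z)=-\int|z-y|^{2-d}\,\tau(\mathrm dy)\quad(d\geq3).
\]
We normalize the distributional Laplacian so that $\Delta V^\tau=\tau$. By Lemma~\ref{lem:mu}(iii), $V^\tau$ is continuous whenever $\tau$ is bounded by a multiple of $\hat\mu$. So $\hat\mu$ does not charge polar sets, and $K$ is not polar. For $z\notin K$, the Green function of the complement of $K$ with pole $z$ extends to a nonnegative subharmonic function $G^z$ on $\R^d\setminus\{z\}$. It satisfies $\Delta G^z=\omega^z$ there, and it vanishes on $K$ outside a polar set.

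\section{A criterion for dimension drop}\label{sec:crit}

We will show that the only possible obstacle to our theorems is the following property.

\smallskip
\noindent{\bf (R)} \textit{For every left-infinite word $\xi$, there is a.s.~a continuous function $u\geq0$ on $D$ that vanishes on $K\cap D$ and whose Laplacian is the image of $\rho_\xi\mu$ under $\pi$.}

\begin{proposition}\label{prop:crit}
In either model, if {\rm(R)} fails, then the conclusion of Theorem~\ref{thm:main} holds.
\end{proposition}

Let $\A(\T)$ be the set of probability measures $\sigma$ on $\Sigma$ for which there is a subharmonic function $u\geq0$ on $D$ such that
\[
\Delta u=\hat\sigma\ \text{ on }D,\qquad u(\pi(x))=0\ \text{ for $\mu_\T$-a.e. }x .
\]
This set is convex. It is non-empty, since it contains any lift to $\Sigma$ of the equilibrium measure of $K$. For $w\in\T$, define $\A(\T,w)\supset\A(\T)$ in the same way, but requiring $u(\pi(x))=0$ only for $\mu_\T$-a.e.~$x\notin[w]$. The advantage of $\A(\T,w)$ is that it depends only on the marks outside $w$.

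\begin{lemma}\label{lem:compact}
Almost surely, $\A(\T)$ is weakly compact, and for all $x\in\partial\T$ and $f\in C(\Sigma)$,
\[
\inf_{\sigma\in\A(\T,x|k)}\sigma(f)\ \uparrow\ \min_{\sigma\in\A(\T)}\sigma(f)\qquad\text{as }k\to\infty .
\]
\end{lemma}

\begin{proof}
The sets $\A(\T,x|k)$ decrease and contain $\A(\T)$. For both assertions it is therefore enough to prove the following: if $\sigma_k\in\A(\T,x|k)$ and $\sigma_k\to\sigma$ along a subsequence, then $\sigma\in\A(\T)$.

Write the corresponding functions as $u_k=h_k+V^{\hat\sigma_k}$, with $h_k$ harmonic on $D$. Since $u_k\geq0$ and $V^{\hat\sigma_k}\leq C$ on $D$, we have $h_k\geq-C$. Let $F$ be a compact subset of $\pi^{-1}(D)\setminus\{x\}$ with $\mu(F)>0$, and let $\tau$ be the image of $\mu|_F$. For large $k$ the set $F$ is disjoint from $[x|k]$, so
\begin{equation}\label{eq:pairing}
0=\int u_k\,\mathrm d\tau=\int h_k\,\mathrm d\tau+\int V^\tau\,\mathrm d\hat\sigma_k .
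\end{equation}
As $V^\tau$ is continuous, the integrals $\int h_k\,\mathrm d\tau$ are bounded. By Harnack's inequality, a further subsequence of $h_k$ converges locally uniformly to a harmonic function $h$.

The subharmonic function $u=h+V^{\hat\sigma}$ is a distributional limit of the $u_k$. It is thus nonnegative almost everywhere, hence everywhere. Passing to the limit in \eqref{eq:pairing} gives $\int u\,\mathrm d\tau=0$ for every $F$ as above. Since $\mu$ is carried by $\pi^{-1}(D)\setminus\{x\}$, we conclude that $\sigma\in\A(\T)$.
\end{proof}

The conditions defining these sets are Borel in the triple formed by the marks, $\sigma$ and $h$. The infima in the lemma are therefore universally measurable functions of the relevant marks.

\begin{proof}[Proof of Proposition~\ref{prop:crit}]
We first construct a test function which separates the branching measure from harmonic measure, and then apply it at many scales.

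{\bf Step 1.} If the normalization of $\rho_\xi\mu$ belongs to $\A(\T)$, then the corresponding $u$ is continuous, and it vanishes on $K\cap D$ by Lemma~\ref{lem:mu}(ii). As (R) fails, there is therefore a $\xi$ for which this normalized measure lies outside $\A(\T)$ with positive probability. On that event, the Hahn--Banach theorem separates it strictly from $\A(\T)$ by a continuous function. We may take this function locally constant with rational values, and there are only countably many such functions. So there is a deterministic locally constant $f$ such that, with $\beta(\T)=\min_{\A(\T)}\sigma(f)$, the integrable variable
\[
Z=\int\big(f-\beta(\T)\big)\rho_\xi\,\mathrm d\mu
\]
is negative with positive probability. By martingale convergence, there is an event $\mathcal C$ depending on finitely many marks such that $\E[Z\ind_{\mathcal C}]=-3c_0<0$.

For $x\in\partial\T$, set
\[
\Psi_k(\T,x)=\ind_{\mathcal C}\Big(f(x)-\inf_{\sigma\in\A(\T,x|k)}\sigma(f)\Big).
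\]
These functions are uniformly bounded, and they decrease to $\ind_{\mathcal C}(f(x)-\beta(\T))$ by Lemma~\ref{lem:compact}. Hence
\begin{equation}\label{eq:positive}
\int\Psi_k(\T,x)\,\sigma(\mathrm dx)\geq0\quad\text{for every $\sigma\in\A(\T)$ carried by }\partial\T .
\end{equation}
For large $k$, the value $\Psi_k(\T,x)$ depends only on $x|k$ and on the marks outside $x|k$. By dominated convergence and \eqref{eq:weight}, we can fix such a $k$ for which moreover
\begin{equation}\label{eq:negative}
\E\int\Psi_k(\T,x)\,r_v^{-\delta}|g_v'(x)|^\delta\,\mu(\mathrm dx)\leq-c_0\quad\text{whenever $v$ ends with }\xi_k .
\end{equation}
For $x\in\partial\T$ and $j\geq1$, write $x=vy$ with $|v|=(2j-1)k$, and define
\[
Y_j(x)=\ind_{\{v\text{ ends with }\xi_k\}}\,\Psi_k(\T_v,y),\qquad S_n=Y_1+\cdots+Y_n .
\]
Then $S_n(x)$ depends only on $x|2kn$ and on the marks outside $x|2kn$.

{\bf Step 2.} Consider the Peyri\`ere probability measure $\Q$ on pairs (marks, ray), given by $\Q[H]=\E\int H\,\mathrm d\mu$. Let $\F_n$ be generated by $x|n$ and the marks outside $x|n$. If $H$ is a bounded function of the marks outside $v$ and $\Psi$ is bounded, Lemma~\ref{lem:mu}(i) and independence give
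\begin{equation}\label{eq:spine}
\Q\big[H\,\ind_{\{x\in[v]\}}\,\Psi(\T_v,y)\big]=\E\big[H\ind_{\{v\in\T\}}\big]\cdot\E\int\Psi(\T,y)\,|g_v'(y)|^\delta\,\mu(\mathrm dy),
\end{equation}
where $x=vy$ on the left. By \eqref{eq:dist} and \eqref{eq:spine}, given $\F_{(2j-2)k}$, the next $k$ letters of $x$ spell $\xi_k$ with probability at least $C^{-1}\nu([\xi_k])>0$. When they do, \eqref{eq:negative} and \eqref{eq:spine} give $\Q[Y_j\mid\F_{(2j-1)k}]\leq-c_0/C$. Otherwise $Y_j=0$. Therefore
\[
\Q[Y_j\mid\F_{(2j-2)k}]\leq-2c_1
\]
for a constant $c_1>0$. The variable $Y_j$ is bounded and $\F_{2jk}$-measurable, so Azuma's inequality yields $\Q(S_n\geq-c_1n)\leq e^{-c_2n}$ with $c_2>0$.

Let $B_n$ be the set of $v\in\T$ of length $2kn$ such that $S_n\geq-c_1n$ on $[v]\cap\partial\T$. The event $\{v\in B_n\}$ depends only on the marks outside $v$. Using \eqref{eq:spine} with $\Psi=1$, we obtain $\E\sum_{v\in B_n}r_v^\delta\leq Ce^{-c_2n}$. For sufficiently small $\ve\in(0,\delta)$, it follows that
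\[
\E\sum_{n\geq1}\sum_{v\in B_n}r_v^{\delta-\ve}\leq C\sum_{n\geq1}\theta_0^{-2kn\ve}e^{-c_2n}<\infty .
\]
Consequently the $\sigma$-compact set
\[
E=\pi\big(\{x\in\partial\T\colon x|2kn\in B_n\text{ for all large }n\}\big)
\]
has dimension at most $\delta-\ve$ almost surely.

{\bf Step 3.} Fix marks for which the preceding lemmas hold in all the trees $\T_v$, and fix $z\notin K$. Lift $\omega^z$ to a measure $\omega$ on $\partial\T$ by sending each point of $K$ to its lexicographically first preimage. If $\omega([v])>0$, let $\omega_v(B)=\omega(vB)/\omega([v])$.

For all sufficiently long $v\in\T$ we have $z\notin g_v(D)$. Every preimage under $\pi$ of a point of $g_v(D)$ begins with $v$. So a positive multiple of $G^z\circ g_v$ is a nonnegative subharmonic function on $D$ with Laplacian $\hat\omega_v$. It vanishes $\hat\mu_{\T_v}$-a.e.~by Lemma~\ref{lem:mu}(i), because $G^z$ vanishes $\hat\mu$-a.e. Hence $\omega_v\in\A(\T_v)$.

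By \eqref{eq:positive}, for all large $j$, the conditional mean of $Y_j$ under $\omega$ given $x|(2j-2)k$ is nonnegative. With the marks fixed, $Y_j$ is a function of $x|2jk$. The strong law for bounded martingale differences now shows that $\liminf S_n/n\geq0$ for $\omega$-a.e.~$x$. Thus $\omega^z$ is carried by $E$.
\end{proof}

\section{Random trees}\label{sec:random}

It remains to disprove (R). We begin with the planar model. We say that $J$ is \emph{flat} if $\psi(J)\subset\R$ for some univalent map $\psi$ on $D$. In that case, by \eqref{eq:phi}, each set $\phi_\xi(J)$ lies on a straight line. The next lemma is valid whether or not $A$ is deterministic.

\begin{lemma}\label{lem:zero}
Suppose that $J$ is not flat. Almost surely, if $H$ is harmonic on a connected open set $U$ meeting $K$, and $H=0$ on $K\cap U$, then $H=0$ on $U$.
\end{lemma}

\begin{proof}
Assume that $H\neq0$. Its critical points are isolated and $K$ is perfect. So there is $w\in\T$ such that $K\cap J_w$ lies on a compact regular analytic arc.

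Let $\mathcal S$ be the set of trees in which the set of children of every vertex is a possible value of $A$. Fix a left-infinite word $\xi$, and let $t\in\mathcal S$. By (P), there are descendants $v_n$ of $w$, ending with $\xi_n$, such that $\T_{v_n}$ and $t$ agree for $n$ generations. The set $K\cap J_{v_n}$ lies within distance $O(r_{v_n}^2)$ of a line. Its magnified copy $\langle g_{v_n}\rangle(\pi(\partial\T_{v_n}))$ thus lies within distance $O(r_{v_n})$ of a line. Letting $n\to\infty$, we see that $\phi_\xi(\pi(\partial t))$ is contained in a line, for every $t\in\mathcal S$.

Choose $t\in\mathcal S$ whose root has two distinct children $i,j$, with at least two rays passing through $j$. These rays determine the line. It is therefore unchanged when we replace the subtree at $i$ by an arbitrary element of $\mathcal S$. Since all the $p_l$ are positive, every point of $\Sigma$ is a ray of some element of $\mathcal S$. Hence $\phi_\xi\circ g_i$ maps $J$ into a line, and $J$ is flat, a contradiction.
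\end{proof}

In the flat case we use reflection instead. The \emph{symmetrization} of a function $u$ on a disc centred on $\R$ is $(u(z)+u(\bar z))/2$. It has the same values as $u$ on $\R$. It also has the same Laplacian, provided $\Delta u$ is a signed measure carried by $\R$. The substitute for Lemma~\ref{lem:zero} is:

\smallskip
\noindent{\bf (S)} \textit{If $H(z)=H(\bar z)$ is harmonic near $x\in\R$ and has real zeros accumulating at $x$, then $H=0$ near $x$.}

\smallskip\noindent
Indeed, $H$ vanishes on a real interval by analyticity, and so does its normal derivative. We will also use the fact that removing a compact totally disconnected set from a planar domain leaves a connected dense subset.

\begin{proposition}\label{prop:random}
In the planar model, {\rm(R)} fails if $A$ is not deterministic.
\end{proposition}

\begin{proof}
Choose $i\neq j$ with $\PP(\{i,j\}\subset A)>0$, and a word $v$. If $J$ is flat, fix a univalent $\psi$ with $\psi(J)\subset\R$, and take $v$ so long that $\psi(J_v)\subset B\subset\psi(D)$ for some open disc $B$ centred on $\R$. Let $\T'$ be obtained from $\T$ by resampling the marks of $\T_{vi}$. With positive probability, $vi$ and $vj$ belong to $\T$ and the mark of $vi$ is changed. On this event $\mu_\T-\mu_{\T'}$ is carried by $[vi]$, and it is non-zero because the two measures have different supports.

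Assume (R), and let $u,u'$ be the functions associated with $\T,\T'$ and some fixed $\xi$. On the above event, $H=u-u'$ is continuous, harmonic on $D\setminus J_{vi}$, and zero on $K\cap J_{vj}$, while $\Delta H\neq0$. If $J$ is not flat, Lemma~\ref{lem:zero} and continuity give $H=0$, which is absurd. If $J$ is flat, the symmetrization of $H\circ\psi^{-1}$ on $B$ vanishes near $\psi(K\cap J_{vj})$ by (S). It then vanishes on $B\setminus\psi(J_{vi})$, and hence on $B$. This is again absurd, as its Laplacian is non-zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:perc}]
Choose words $v,w$ whose closed cubes $Q_v,Q_w$ are disjoint and contained in $D$. Let $\T'$ be obtained by resampling $\T_v$. Since $p<1$, the offspring number $|A|$ is not constant, so $\mu(\Sigma)$ has positive variance. Thus, with positive probability, $v,w\in\T$ and $\mu_\T([v])\neq\mu_{\T'}([v])$.

Assume (R), and on this event form $H=u-u'$ as before. The function $H$ is harmonic on the connected set $D\setminus Q_v$ and vanishes on $F=\pi([w]\cap\partial\T)$. The total mass of $\Delta H$ is non-zero. So $H$ does not have compact support in $D$, and it is not identically zero on $D\setminus Q_v$.

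Take a point of $F$ at which the order of vanishing $l\geq 1$ of $H$ is minimal. All partial derivatives of order $l-1$ vanish on $F$, and one of them has non-zero gradient at this point. Consequently, for some $w'\in\T$, the set $\pi([w']\cap\partial\T)$ lies in a compact piece of a smooth hypersurface. For descendants $a$ of $w'$, the magnified sets $\pi(\partial\T_a)$ then lie in slabs whose width tends to $0$ as $|a|\to\infty$.

Now fix $n$ with $2\sqrt d\,b^{-n}\leq1/2$. By (P), there are arbitrarily long descendants $a$ of $w'$ for which $\T_a$ contains all words of length $n$. For these, $\pi(\partial\T_a)$ meets every grid cube of side $b^{-n}$, so it lies in no slab of width less than $1/2$. This contradiction disproves (R), and Proposition~\ref{prop:crit} applies.
\end{proof}

\section{Cantor repellers}\label{sec:rep}

We now take $A=\{1,\ldots,N\}$ in the planar model, and identify $\Sigma$ with $J=K$, so that $\mu=\nu$. \emph{Throughout this section we assume {\rm(R)} and seek a contradiction.} For each $\xi$ we thus have a continuous function $u_\xi\geq0$ on $D$ with
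\[
u_\xi=0\ \text{ on }J,\qquad\Delta u_\xi=|\phi_\xi'|^\delta\,\nu .
\]
By the minimum principle, $u_\xi>0$ on $D\setminus J$. Conformal invariance of the Laplacian and \eqref{eq:nu} show that
\begin{equation}\label{eq:pull}
\Delta u=F\nu\quad\Longrightarrow\quad\Delta(u\circ g_v)=(F\circ g_v)\,|g_v'|^\delta\,\nu .
\end{equation}

The first two lemmas dispose of the previously known cases. Their proofs adapt the ideas of \cite{MV,V92,V93} and are included for completeness.

\begin{lemma}\label{lem:nonlinear}
The maps $\phi_\xi$ are not all equal.
\end{lemma}

\begin{proof}
Suppose that they are all equal to $\phi$, and let $u$ be one of the $u_\xi$. Since $\langle\phi\circ g_i\rangle=\phi$, in the coordinate $\phi$ each $g_i$ is an affine map, with slope $\lambda_i$ of modulus less than $1$. We work in this coordinate. If $J$ is flat, we also apply a rigid motion so that $J\subset\R$, and the $g_i$ then have real coefficients.

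Let $B\supset J$ be an open disc centred at $0$. For large $n$, the function $U_{i,n}=|\lambda_i|^{-n\delta}u\circ g_i^n$ is defined on $B$. In the flat case we replace it by its symmetrization. It vanishes exactly on $B\cap g_i^{-n}(J)$ and is harmonic elsewhere. By \eq\eqref{eq:pull}, its Laplacian near $J$ equals $\Delta u$. The difference of any two of these functions is thus harmonic near $J$ and zero on $J$. It vanishes near a point of $J$, by Lemma~\ref{lem:zero} or by (S), and hence on all of $B$.

Letting $B$ increase, we obtain a continuous function $U$ on $\CC$ with $U\circ g_i=|\lambda_i|^\delta U$ for every $i$. Its zero set is non-empty and contains no segment. The maps $g_1$ and $g_2$ have different fixed points, so their commutator is a translation by some $\tau\neq0$, and it preserves $U$. Conjugating by $g_1^n$ shows that each $\lambda_1^n\tau$ is a period of $U$. The closed group of periods is not discrete, so it contains a line. Then so does the zero set of $U$, a contradiction.
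\end{proof}

\begin{lemma}\label{lem:nonflat}
The set $J$ is not flat.
\end{lemma}

\begin{proof}
Suppose that it is, and fix $\xi,\eta$. After composing with rigid motions, $\phi_\xi$ and $\phi_\eta$ map $J$ into $\R$. Use the first of these maps as a coordinate, and let $\psi$ be the second map written in this coordinate. On a small disc $B$ centred at a point of $J$, the map $\psi$ is real on the real diameter $I$, because $J$ is perfect. We may assume that $\psi'>0$ on $I$. The function $W=(\psi')^\delta$ is holomorphic on $B$, and the symmetrizations $u_1,u_2$ of $u_\xi,u_\eta$ satisfy $\Delta u_2=W\Delta u_1$. By Weyl's lemma,
\[
F=2\,(\partial_z u_2-W\partial_z u_1)
\]
is holomorphic on $B$.

Call $(a,b)\subset I\setminus J$ a gap if $a,b\in J\cap I$. On a gap the normal derivatives of $u_1,u_2$ vanish, so $F=(u_2-Wu_1)'+W'u_1$ there. As $u_1$ and $u_2$ vanish at the endpoints,
\begin{equation}\label{eq:gap}
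\int_a^bF(x)\,\mathrm dx=\int_a^bW'(x)\,u_1(x)\,\mathrm dx .
\end{equation}
Every point of $J\cap I$ is a limit of gaps. Dividing \eqref{eq:gap} by $b-a$ and using the continuity of $u_1$, we find that $F=0$ on $J\cap I$. Hence $F=0$ on $B$. Since $u_1>0$ on gaps, \eqref{eq:gap} now forces $W'$ to have a zero in every gap. So $W$ is constant, $\psi$ is affine, and $\phi_\xi=\phi_\eta$ by our normalization. As $\xi,\eta$ were arbitrary, this contradicts Lemma~\ref{lem:nonlinear}.
\end{proof}

For left-infinite words $\xi,\eta$, define a holomorphic function on $\phi_\xi(D)$ by
\[
R_{\xi,\eta}=\big((\phi_\eta\circ\phi_\xi^{-1})'\big)^{\delta/2},\qquad R_{\xi,\eta}(0)=1 .
\]
In the coordinate $\phi_\xi$ we then have
\begin{equation}\label{eq:ratio}
\Delta u_\eta=|R_{\xi,\eta}|^2\,\Delta u_\xi .
\end{equation}
For a non-empty word $v$, let $x_v\in J$ be the fixed point of $g_v$, let $\lambda_v=g_v'(x_v)$ be its multiplier, and let $\zeta(v)=\cdots vvv$. We next find a periodic point at which the Taylor expansion of \eqref{eq:ratio} has no missing terms and no resonances up to a prescribed order. The link between real multipliers and invariant curves used in the proof is known for rational maps \cite{EvS}.

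\begin{lemma}\label{lem:periodic}
There is a left-infinite word $\eta$ such that, for every $n\geq1$, some word $v$ satisfies:
\begin{enumerate}
\item[(i)] the derivatives of $R_{\zeta(v),\eta}$ of orders $0,\ldots,n$ are non-zero at $\phi_{\zeta(v)}(x_v)$;
\item[(ii)] none of $\lambda_v,\lambda_v^2,\ldots,\lambda_v^n$ is real.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:nonlinear} there are $\xi,\eta$ for which $\psi=\phi_\eta\circ\phi_\xi^{-1}$ is not affine. The functions $P=R_{\xi,\eta}$ and $P^*=R_{\eta,\xi}$ are non-constant and satisfy
\[
P(z)\,P^*(\psi(z))=1 .
\]
They cannot both be polynomials. Indeed, if they were, we could continue $\psi'=P^{2/\delta}$ analytically along a ray $te^{i\vartheta}$, $t\geq0$, avoiding the zeros of $P$. On this ray $\psi'\sim c\,t^{2\deg P/\delta}$ with $c\neq0$, so $\psi\to\infty$. Both factors in the last display would then tend to infinity. Exchanging $\xi$ and $\eta$ if necessary, we may assume that $R_{\xi,\eta}$ is not a polynomial.

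Each derivative of $R_{\xi,\eta}$ has only finitely many zeros in $\phi_\xi(J)$. So there is $x\in J$ such that those of order at most $n$ are non-zero at $\phi_\xi(x)$. The quantity
\[
R_{\zeta,\eta}^{(j)}(\phi_\zeta(y))=\Big(\frac1{\phi_\zeta'(y)}\frac{\mathrm d}{\mathrm dy}\Big)^j\Big(\frac{\phi_\eta'(y)}{\phi_\zeta'(y)}\Big)^{\delta/2}
\]
is continuous in $(\zeta,y)$. Hence there is $l$ such that (i) holds for every word that begins with $x|l$ and ends with $\xi_l$.

Suppose that (ii) fails for all these words, so that $\lambda_v^{M}$ is real for each of them, with $M=n!$. Given a left-infinite word $\alpha$, a point $y\in J$ and $k\geq l$, consider the concatenation
\[
v=(x|k)\,\alpha_k\,(y|k)\,\xi_l,
\]
and denote its multiplier by $\Lambda_k(\alpha,y)$. As $k\to\infty$, we have $x_v\to x$ and $g_{(y|k)\xi_l}(x_v)\to y$. The chain rule, \eqref{eq:koebe} and Koebe's theorem give
\[
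\Lambda_k(\alpha,y)=g_{(x|k)\alpha_k}'(0)\cdot\phi_\alpha'(y)\cdot g_{(y|k)\xi_l}'(x)\cdot(1+o(1)).
\]
The first factor does not depend on $y$, and the third does not depend on $\alpha$. With $\chi=\phi_\eta'/\phi_\xi'$, it follows that
\[
\frac{\Lambda_k(\eta,y)\,\Lambda_k(\xi,x)}{\Lambda_k(\xi,y)\,\Lambda_k(\eta,x)}\longrightarrow\frac{\chi(y)}{\chi(x)} .
\]
Thus the harmonic function $\operatorname{Im}\big((\chi/\chi(x))^M\big)$ vanishes on $J$. By Lemmas~\ref{lem:zero} and~\ref{lem:nonflat} it vanishes on $D$. Then $\chi$ is constant, which contradicts the choice of $\xi$ and $\eta$.
\end{proof}

The following bound, and its proof, are a planar version of the argument of Li \cite{Li}; see also \cite{CM}.

\begin{lemma}\label{lem:count}
Let $\gamma\geq1$, and let $\mathcal V$ be a complex vector space of continuous functions on $\CC$, of finite dimension $M$. Suppose that for every $f\in\mathcal V$ the function $|f|^2$ is subharmonic, and $f(z)=O(|z|^\gamma)$ as $z\to\infty$. Then $M\leq e^3(2\gamma+1)$.
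\end{lemma}

\begin{proof}
Let $I_r(f)$ be the mean of $|f|^2$ on the circle $|z|=r$. By the maximum principle and finite dimensionality, the Hermitian form $I_r$ is positive definite on $\mathcal V$ for large $r$. In a fixed basis, $\det I_r=O(r^{2\gamma M})$. Put $s=1+1/\gamma$. There must be arbitrarily large $r$ such that
\[
\det I_{sr}\leq s^{(2\gamma+1)M}\det I_r\leq e^{3M}\det I_r .
\]
For such an $r$, choose a basis $f_1,\ldots,f_M$ that is orthonormal for $I_{sr}$ and orthogonal for $I_r$. Then $\prod_iI_r(f_i)\geq e^{-3M}$, so $\sum_iI_r(f_i)\geq e^{-3}M$ by the inequality of arithmetic and geometric means. On the other hand, for $|z|=r$, the bound on the Poisson kernel gives
\[
\sum_i|f_i(z)|^2=\sup_{I_{sr}(f)=1}|f(z)|^2\leq\frac{s+1}{s-1}=2\gamma+1 .
\]
Averaging over the circle $|z|=r$ completes the proof.
\end{proof}

\begin{proposition}\label{prop:det}
Property {\rm(R)} fails when $A=\{1,\ldots,N\}$.
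\end{proposition}

\begin{proof}
Choose $n$ so large that
\begin{equation}\label{eq:n}
\tfrac12(n+1)(n+2)>e^3\big(2(n+\delta)+1\big).
\end{equation}
Take $\eta$ and $v$ from Lemma~\ref{lem:periodic}, and write $\zeta=\zeta(v)$, $\lambda=\lambda_v$. For integers $j,l\geq0$, set
\[
\kappa_{jl}=|\lambda|^\delta\,\lambda^j\,\bar\lambda^{\,l}.
\]
If $\kappa_{jl}=\kappa_{j'l'}$, then $j+l=j'+l'$ and $\lambda^{j-j'}$ is real. By Lemma~\ref{lem:periodic}(ii), each $\kappa_{jl}$ with $j+l\leq n$ therefore differs from all the other $\kappa_{j'l'}$.

{\bf A compact operator.} Let $D_0\subset D$ be a closed Jordan domain whose interior contains the closures of all the $g_i(D)$. Let $X$ be the Banach space, with the supremum norm, of continuous functions $f\colon D_0\to\CC$ that vanish on $J$ and are harmonic in $\operatorname{int}D_0\setminus J$. Since $g_v^{-1}(J)=J$, the formula $\mathcal Kf=f\circ g_v$ defines a bounded operator on $X$. As $u_\eta$ is positive on $\partial D_0$, the maximum principle gives $|f|\leq C\|f\|\,u_\eta$ for $f\in X$. The unit ball of $X$ is thus equicontinuous at the points of $J$. It is equicontinuous at the other interior points by harmonicity. By the Arzel\`a--Ascoli theorem, $\mathcal K$ is compact.

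{\bf Its eigenvalues.} We claim that $\kappa=\kappa_{jl}$ is an eigenvalue of $\mathcal K$ whenever $j+l\leq n$. Use the coordinate $z=\phi_\zeta-\phi_\zeta(x_v)$. Since $\zeta v=\zeta$, the map $g_v$ becomes $z\mapsto\lambda z$. Put $\sigma=\Delta u_\zeta$. This measure has no atoms, and its support contains $0$. By \eqref{eq:pull},
\[
\Delta f=F(z)\,\sigma\quad\Longrightarrow\quad\Delta(\mathcal Kf)=|\lambda|^\delta F(\lambda z)\,\sigma .
\]
On a small disc $B$ centred at $0$, expand $R_{\zeta,\eta}$ as $\sum_ia_iz^i$, where $a_0,\ldots,a_n\neq0$ by Lemma~\ref{lem:periodic}(i). By \eqref{eq:ratio}, for every polynomial $P$ and every $k\geq0$, we have on $B$
\begin{equation}\label{eq:expansion}
\Delta\big(\kappa^{-k}\mathcal K^kP(\mathcal K)u_\eta\big)=\bigg(\sum_{j',l'\geq0}\Big(\frac{\kappa_{j'l'}}{\kappa}\Big)^kP(\kappa_{j'l'})\,a_{j'}\bar a_{l'}\,z^{j'}\bar z^{\,l'}\bigg)\sigma .
\end{equation}

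Suppose that $\kappa$ is not an eigenvalue. By the Riesz theory of compact operators, $X=X_1\oplus X_2$ with $X_1,X_2$ closed and invariant. Here $X_1$ is the finite-dimensional sum of the generalized eigenspaces for the eigenvalues of modulus at least $|\kappa|$, and the spectral radius of $\mathcal K$ on $X_2$ is less than $|\kappa|$. Let $P_1$ be the characteristic polynomial of $\mathcal K$ on $X_1$, and put
\[
P(t)=P_1(t)\prod_{j'+l'\leq j+l,\ (j',l')\neq(j,l)}(t-\kappa_{j'l'}).
\]
Then $P(\kappa)\neq0$ and $P(\mathcal K)u_\eta\in X_2$. Hence $\kappa^{-k}\mathcal K^kP(\mathcal K)u_\eta\to0$ uniformly, and the left side of \eqref{eq:expansion} tends to $0$ as a distribution. On the right side, all terms with $j'+l'\leq j+l$ vanish except the one indexed by $(j,l)$. The terms of higher degree contribute $O(|\lambda|^k)$ in total. So the right side converges to
\[
P(\kappa)\,a_j\bar a_l\,z^j\bar z^{\,l}\,\sigma,
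\]
which is not zero on $B$. This proves the claim.

{\bf The count.} For $j+l\leq n$, let $f_{jl}\in X$ be an eigenfunction for $\kappa_{jl}$. It is not identically zero on $B$, because $g_v^k(D_0)\subset B$ for large $k$. The relation $f_{jl}(\lambda z)=\kappa_{jl}f_{jl}(z)$ extends $f_{jl}|_B$ to a continuous function on the whole $z$-plane, and
\[
f_{jl}(z)=O\big(|z|^{j+l+\delta}\big)\qquad\text{as }z\to\infty .
\]
These $(n+1)(n+2)/2$ functions are linearly independent, as their eigenvalues are distinct.

On each disc $\lambda^{-k}B$, any linear combination $f$ of them is a rescaled element of $X$. So $f$ is harmonic near every point where it does not vanish, and $|f|^2$ satisfies the local sub-mean inequality at such points. At the zeros of $f$ this inequality is trivial. Thus $|f|^2$ is subharmonic on $\CC$. Lemma~\ref{lem:count} with $\gamma=n+\delta$ now contradicts \eqref{eq:n}.
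\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:volberg}]
Since every $p_i$ is positive, either $A$ is not deterministic or $A=\{1,\ldots,N\}$ almost surely. By Propositions~\ref{prop:random} and~\ref{prop:det}, property (R) fails in both cases. Proposition~\ref{prop:crit} and Lemma~\ref{lem:mu}(iii) then give the theorem. The corollary is the second case.
\end{proof}

\noindent{\bf Remark.} The lower bound of \cite{Lin} by the dimension of the visibility measure has no general analogue for Brownian motion. If $K=J$ and the $g_i$ are similarities with a common ratio, then the visibility measure, which chooses each letter uniformly, has dimension $\delta$. By Corollary~\ref{cor:volberg}, harmonic measure has strictly smaller dimension.

\end{document}
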